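# The global attractor conjecture holds with diffusion, although solutions can blow up

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the global attractor conjecture for complex-balanced mass-action reaction–diffusion systems. Every renormalized solution in which all species are initially present becomes smooth after a finite time and converges exponentially to the positive equilibrium. There is no restriction on the dimension, the diffusion coefficients, the reaction orders or the boundary equilibria. We also show that the waiting time is necessary: in every dimension, some detailed-balanced, mass-conserving network has a smooth positive solution that blows up in finite time.

## 1. Introduction

Consider $N$ species and finitely many reactions $y\to y'$ between complexes $y,y'\in\mathbb Z_{\ge0}^N$, with rate constants $k_{y\to y'}>0$. Let $\Omega\subset\mathbb R^n$ be a smooth, bounded, connected domain, and let $d_i>0$. We study

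$$\partial_tu_i-d_i\Delta u_i=f_i(u),\qquad \partial_\nu u_i|_{\partial\Omega}=0,\qquad f(u)=\sum_{y\to y'}k_{y\to y'}u^y(y'-y).\tag{1}$$

Let $S$ be the span of the vectors $y'-y$. A bar denotes the average over $\Omega$.

The system is *complex balanced* if, at some positive state, inflow equals outflow at every complex. It is *detailed balanced* if at some positive state every reaction is balanced by its reverse. A complex-balanced network is *weakly reversible*: every reaction lies on a directed cycle. Moreover, for every positive $a$, the set $a+S$ contains exactly one positive equilibrium, and that equilibrium is complex balanced [12, 13].

### Previous results

**Without diffusion.** Van der Schaft, Rao and Jayawardhana [17, §4] assert that positive trajectories of detailed-balanced networks converge to the positive equilibrium. Their argument does not exclude convergence to *boundary equilibria*, where some species vanish. Excluding this for complex-balanced systems is the global attractor conjecture. After partial results such as [2], it was proved for ordinary differential equations in preprints of Craciun [4] and OpenAI [14].

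**Convergence with diffusion.** Fischer [9] constructed global renormalized solutions of every complex-balanced system (1). Fellner and Tang [8], building on [6], proved exponential convergence in $L^1$ when there are no boundary equilibria. They also raised the conjecture for (1). With boundary equilibria, convergence was known for particular networks or under additional hypotheses on the solution [5, 6, 8].

**Regularity.** Classical solutions are global for quadratic systems with mass control [3, 7]. Pierre and Schmitt [15, 16] showed that mass dissipation alone does not prevent blow-up, but their examples do not come from balanced networks. The recent paper [1] describes global classical existence for reaction networks as a major open problem.

### New results

**Theorem A.** *Let (1) be complex balanced. Let $u_0\ge0$ satisfy $u_{0,i}\log u_{0,i}\in L^1(\Omega)$ and $u_{0,i}\not\equiv0$ for every $i$. Let $u^\infty$ be the positive equilibrium in $\bar u_0+S$. Then every global renormalized solution with data $u_0$ is smooth on $\overline\Omega\times[T,\infty)$ for some $T<\infty$. For each $k$ there are $C,\lambda>0$ such that*

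$$\|u(t)-u^\infty\|_{C^k(\overline\Omega)}\le Ce^{-\lambda t}\qquad(t\ge T).$$

**Theorem B.** *Let $n\ge1$, and let $d>0$ with $d\ne1$. There is a network with twelve species that is detailed balanced at $(1,\dots,1)$, conserves a total mass with positive weights, and has the following property. Take $d_1=d$ and $d_2=\dots=d_{12}=1$. Then on every $\Omega$ there are smooth, strictly positive initial data whose classical solution becomes unbounded in finite time.*

The condition $d\ne1$ is necessary: with equal diffusion coefficients, the entropy density obeys a maximum principle. The reactions in Theorem B have high order, and we do not determine the least order that permits blow-up. The constants in Theorem A depend on the solution and are not explicit.

Theorem A rests on two new estimates:

- an $\varepsilon$-regularity theorem for reactions of arbitrary order (Theorem 4);
- a Harnack inequality for each individual species of any mass-action system (Theorem 6).

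Together they show that $\bar u$ eventually solves a mass-action ODE with bounded time-dependent rate constants. The method of [14] then keeps $\bar u$ away from the boundary.

### Standard facts

For $0<t\le2$ and $1\le q\le q'\le\infty$, the Neumann heat semigroup satisfies

$$\|e^{td_i\Delta}\|_{L^q\to L^{q'}}\le Ct^{-\frac n2(\frac1q-\frac1{q'})},\qquad \|e^{td_i\Delta}\operatorname{div}\|_{L^1\to L^1}\le Ct^{-1/2}.$$

Its kernel has a positive lower bound when $t$ is bounded away from zero. With $p=2+4/n$, the Gagliardo–Nirenberg inequality reads $\|\varphi\|_p^p\le C\|\varphi\|_2^{4/n}\|\varphi\|_{H^1}^2$. We also use the local boundedness and Hölder estimates for the heat equation, up to a Neumann boundary.

## 2. Renormalized solutions

In Sections 2 and 3 we assume the hypotheses of Theorem A. Put

$$H(u)=\sum_i\big(u_i\log(u_i/u_i^\infty)-u_i+u_i^\infty\big),\qquad \mu=\nabla H(u).$$

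Complex balance gives $\sum k_{y\to y'}(u^\infty)^y(e^{y'\cdot\mu}-e^{y\cdot\mu})=0$. Hence, for positive $u$,

$$-\nabla H\cdot f=\sum_{y\to y'}k_{y\to y'}(u^\infty)^y\big[e^{y'\cdot\mu}-e^{y\cdot\mu}-e^{y\cdot\mu}(y'-y)\cdot\mu\big]\ge0.\tag{2}$$

Every mass-action vector field has the form

$$f_i=f_i^+-u_iL_i,\tag{3}$$

where $f_i^+$ and $L_i$ are polynomials with nonnegative coefficients.

For a function $\xi(u)$ and $P\in(\mathbb R^n)^N$, write

$$\mathcal A^\xi_u(P)=\sum_{i,j}d_i\,\partial_i\partial_j\xi(u)\,P_i\cdot P_j,\qquad J^\xi_u(P)=\sum_id_i\,\partial_i\xi(u)\,P_i .$$

Following [9], a *renormalized solution* is a nonnegative $u\in L^\infty_{\rm loc}([0,\infty);L^1)$ with $\sqrt{u_i}\in L^2_{\rm loc}([0,\infty);H^1)$ such that, for almost every $t$,

$$\Big[\int_\Omega\xi(u)\psi\Big]_0^t=\int_0^t\!\!\int_\Omega\Big(\xi(u)\partial_t\psi-\psi\mathcal A^\xi_u(\nabla u)-J^\xi_u(\nabla u)\cdot\nabla\psi+\psi\,\nabla\xi(u)\cdot f(u)\Big).\tag{4}$$

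Here $\psi$ is any smooth function on $\overline\Omega\times[0,\infty)$, and $\xi$ is any smooth function on $[0,\infty)^N$ with compactly supported gradient. The gradient of $u_i$ means $2\sqrt{u_i}\,\nabla\sqrt{u_i}$.

**Truncation.** Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Put $u^\delta=u+\delta\mathbf 1$. Call $\Phi\ge0$ *admissible* if:

- it is continuous on the closed orthant and smooth in its interior;
- it equals $H$ for large $|u|$;
- $|\nabla\Phi(u^\delta)|=O(|\log\delta|)$ as $\delta\to0$, uniformly for bounded $u$.

Define $\Theta_M$ by $\Theta_M(0)=0$ and $\Theta_M'(s)=\chi(M^{-1}\log(2+s))$. Then $\xi(u)=\Theta_M(\Phi(u^\delta))$ is allowed in (4). For large $M$,

$$\begin{aligned}
\mathcal A_u^\xi(\nabla u)&=\Theta_M'\,\mathcal A^\Phi_{u^\delta}(\nabla u)+O\big(1_{\{\Phi(u^\delta)\ge e^M-2\}}|\nabla\sqrt u|^2\big),\\
J^\xi_u&=\Theta_M'\,J^\Phi_{u^\delta},\\
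\nabla\xi(u)\cdot f(u)&=\Theta_M'\,(\nabla\Phi\cdot f)(u^\delta)+O_M(\delta|\log\delta|).
\end{aligned}\tag{5}$$

The first line follows from

$$|\Theta_M''(s)|\le \frac{C}{(2+s)\log(2+s)},\qquad \sum_iu_i|\partial_iH|^2\le C(2+H)\log(2+H).$$

On bounded time intervals, both errors in (5) vanish in $L^1$ when first $\delta\to0$ and then $M\to\infty$.

The next lemma is due to Fischer [10].

**Lemma 1.** *For almost every $t$, we have $\bar u(t)\in\bar u_0+S$ and*

$$\int_\Omega H(u(t))+4\sum_id_i\int_0^t\!\!\int_\Omega|\nabla\sqrt{u_i}|^2\le\int_\Omega H(u_0).$$

*Proof.* For the inequality, use (4) and (5) with $\Phi=H$ and $\psi=1$, then (2) and Fatou's lemma.

Now let $q\perp S$ and $L\in\mathbb Z$. Replacing $u_i^\infty$ by $u_i^\infty e^{-Lq_i}$ adds $Lq\cdot u$ and a constant to $H$, and preserves $\nabla H\cdot f\le0$. Apply the inequality to this entropy and let $L\to\pm\infty$. This gives $q\cdot\bar u(t)=q\cdot\bar u_0$. ∎

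Since reaction rates may be unbounded, we must rule out extinction in finite time.

**Lemma 2.** *For every $i$ and almost every $t$, we have $u_i(t)\not\equiv0$.*

*Proof.* For $M\ge1$ and $0<\delta\le\frac12$, put $\zeta_M(u)=\chi(|u|/M)$ and $g_\delta(s)=(s+e^{-1/\delta^2})^\delta$. On $[0,2M]$, the functions $g_\delta$ converge boundedly to $1_{\{s>0\}}$ as $\delta\to0$, and

$$sg_\delta'\le C_M,\qquad (g_\delta')^2\le-C_M\,\delta\, g_\delta''.$$

Take $\xi=\zeta_M^2g_\delta(u_i)$ and $\psi=1$ in (4). By (3), $\nabla\xi\cdot f\ge-C_M$. Young's inequality for the mixed second derivatives gives

$$\Big[\int_\Omega\xi(u)\Big]_s^t\ge\frac{c_M}\delta\int_s^t\!\!\int_\Omega\zeta_M^2|\nabla g_\delta(u_i)|^2-\int_s^ta_M,\qquad a_M=C_M(1+\|\nabla\sqrt u\|_2^2).\tag{6}$$

This holds for almost all $s<t$, and also for $s=0$.

By (6), $\zeta_M\nabla g_\delta(u_i)\to0$ in $L^2$ on bounded time intervals. Therefore

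$$\nabla\big(\zeta_M(u)1_{\{u_i>0\}}\big)=1_{\{u_i>0\}}\nabla[\zeta_M(u)].$$

The right side is bounded by $CM^{-1/2}|\nabla\sqrt u|$. Letting $M\to\infty$ gives $\nabla1_{\{u_i>0\}}=0$. So, for almost every $t$, the function $u_i(t)$ is either positive a.e. or zero a.e.

Put $Y(t)=\int_\Omega\zeta_M^2(u)1_{\{u_i>0\}}$. By Lemma 1, we can fix $M$ so large that $Y(0)>0$ and $Y(t)\in\{0\}\cup[|\Omega|/2,\infty)$ for almost every $t$. By (6), $Y(t)\ge Y(s)-\int_s^ta_M$. Thus $Y$ is positive for small times, and it cannot then drop to zero across an interval on which $\int a_M<|\Omega|/2$. Finitely many overlapping intervals of this kind cover any bounded time interval. ∎

## 3. Eventual regularity

Put $v_i=\sqrt{1+u_i}$. For $b\in[1,\infty)^N$, put

$$e_b=|v-b|^2+|v-b|^p,\qquad p=2+4/n.$$

By Gagliardo–Nirenberg, $e_b$ is integrable on bounded time intervals.

We first construct an entropy centred at an arbitrary bounded state, including states where species vanish. It equals $H$ at infinity, where (2) controls the reactions. Cutting off a relative entropy is an idea from [10].

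**Lemma 3.** *Let $A\ge1$. For each $b\in[1,A]^N$ there is an admissible $\Phi$ such that, in the open orthant,*

$$|v-b|^2\le\Phi\le Ce_b,\qquad \nabla\Phi\cdot f\le C,$$

$$\mathcal A^\Phi_u(P)\ge c\sum_i\frac{|P_i|^2}{1+u_i},\qquad |J^\Phi_u(P)|^2\le Ce_b\,\mathcal A_u^\Phi(P).$$

*The constants $c,C>0$ do not depend on $b$.*

*Proof.* For a large constant $L$, set

$$B=\sum_i\big(v_i^2\log(v_i^2/b_i^2)-v_i^2+b_i^2\big),\qquad \zeta=1-\big(1-\chi(L^{-1}\log|u|)\big)^2,$$

and $\Phi=\zeta B+(1-\zeta)H$. The derivatives of $\zeta$ are supported in $e^L\le|u|\le e^{2L}$. There, with $G=B-H$ and constants independent of $L$,

$$|\nabla\zeta|\le\frac{C\sqrt{1-\zeta}}{L|u|},\qquad|\nabla^2\zeta|\le\frac C{L|u|^2},\qquad|G|\le C|u|,\qquad|\partial_iG|\le C+u_i^{-1/2}.$$

The matrix $\zeta\nabla^2B+(1-\zeta)\nabla^2H$ is diagonal, with quadratic form

$$q(P)=\sum_i\Big(\frac\zeta{1+u_i}+\frac{1-\zeta}{u_i}\Big)|P_i|^2\ge\sum_i\frac{|P_i|^2}{1+u_i}.$$

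The rest of $\nabla^2\Phi$ is $\nabla\zeta\otimes\nabla G+\nabla G\otimes\nabla\zeta+G\nabla^2\zeta$. On its support, both $|P|$ and $\sqrt{1-\zeta}\sum_i|\partial_iG||P_i|$ are at most $C\sqrt{|u|\,q(P)}$. Its contribution to $\mathcal A^\Phi$ is therefore at most $Cq/L$ in absolute value. Fix $L$ so large that $\mathcal A^\Phi\ge cq$, and that $H\ge|v-b|^2\ge|u|/2$ for $|u|\ge e^L$.

Since $B\ge|v-b|^2$, the lower bound on $\Phi$ follows. For $|u|\le e^L$ we have $\Phi\le C|v-b|^2$ and $|J^\Phi|^2\le C|v-b|^2q$. For $|u|\ge e^L$ we have

$$\Phi\le C|u|\log|u|,\qquad |J^\Phi|^2\le C|u|(\log|u|)^2q,\qquad e_b\ge c|u|^{p/2}.$$

These give the upper bounds on $\Phi$ and $J^\Phi$. Finally, by (2),

$$\nabla\Phi\cdot f\le(\zeta\nabla B+G\nabla\zeta)\cdot f\le C,$$

because $\zeta$ has compact support. ∎

Use this $\Phi$ in (4) and (5), with $\psi=\eta^2$ and $\eta(\cdot,0)=0$. Absorb the flux term by Young's inequality, and then let $\delta\to0$ and $M\to\infty$. We obtain

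$$\operatorname*{ess\,sup}_{(0,t)}\int_\Omega\eta^2|v-b|^2+\int_0^t\!\!\int_\Omega\eta^2|\nabla v|^2\le C\int_0^t\!\!\int_\Omega\Big(e_b\big(|\nabla\eta|^2+|\partial_t\eta^2|\big)+\eta^2\Big).\tag{7}$$

For $z=(x,t)$ with $x\in\overline\Omega$ and $r^2\le t$, let $Q_r(z)=(\Omega\cap B_r(x))\times(t-r^2,t)$. Write $\langle\cdot\rangle_r$ for the average over $Q_r(z)$, and define

$$\mathcal E(z,r,b)=r^2+\langle e_b\rangle_r .$$

**Theorem 4 ($\varepsilon$-regularity).** *For each $A\ge1$ there is $\varepsilon_0>0$ with the following property. If $b\in[1,A]^N$ and $\mathcal E(z,r,b)\le\varepsilon_0^2$, then $|v-b|\le1$ a.e. in $Q_{r/2}(z)$.*

*Proof.* We use the excess-decay scheme of partial regularity theory [11]. Let $b\in[1,A+1]^N$, and suppose that $\varepsilon^2=\mathcal E(z,r,b)$ is small. In particular $r\le\varepsilon$ is small.

Apply (7) with a standard cutoff $\eta$ equal to $1$ on $Q_{r/2}$, and apply Gagliardo–Nirenberg to $\eta(v-b)$. This gives

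$$r^2\langle|\nabla v|^2\rangle_{r/2}\le C\varepsilon^2,\qquad\langle|v-b|^p\rangle_{r/2}\le C\varepsilon^p.\tag{8}$$

Fix a smooth compactly supported $\kappa(u)\in[0,1]$ that equals $1$ near $\{\max_iv_i\le A+2\}$. Put $w=\kappa(u)(v-b)$. By (4), each $w_i=\xi_i(u)$ is a weak solution, with zero boundary flux, of

$$\partial_tw_i-d_i\Delta w_i=g_i+\operatorname{div}F_i,$$

where

$$g_i=\nabla\xi_i\cdot f-\mathcal A_u^{\xi_i}(\nabla u),\qquad F_i=\sum_j(d_j-d_i)\,\partial_j\xi_i\,\nabla u_j .$$

Where $|v-b|\le1$, we have $w=v-b$ and $F=0$. Consequently

$$|g|\le C(1+|\nabla v|^2),\qquad|F|\le C|v-b||\nabla v|,\qquad|v-b-w|\le|v-b|^2 .$$

By (8), $\langle r^2|g|+r|F|+|v-b-w|\rangle_{r/2}\le C\varepsilon^2$.

Let $\tilde w$ solve the same linear equations on $\Omega\times(t-r^2/4,t)$, with zero initial data and with $g,F$ multiplied by $1_{Q_{r/2}}$. Duhamel's formula and the $L^1$ semigroup bounds give $\langle|\tilde w|\rangle_{r/2}\le C\varepsilon^2$.

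The components of $h=w-\tilde w$ solve homogeneous Neumann heat equations in $Q_{r/2}$, and $\langle|h|\rangle_{r/2}\le C\varepsilon$. The local linear estimates apply to $h$, by $L^1$ approximation of its initial data and of its sources outside $Q_{r/2}$. So, for some $\gamma\in(0,1)$ and all $\theta\le1/4$,

$$\sup_{Q_{r/4}}|h|\le C\varepsilon,\qquad\operatorname*{osc}_{Q_{\theta r}}h\le C\theta^\gamma\varepsilon .$$

The remainder $R=v-b-h$ satisfies $\langle|R|\rangle_{r/4}\le C\varepsilon^2$ and $\langle|R|^p\rangle_{r/4}\le C\varepsilon^p$. Hölder's inequality gives

$$\langle|R|^2\rangle_{r/4}\le C\varepsilon^{2+a},\qquad a=\frac{p-2}{p-1}.$$

Put $b'=\langle v\rangle_{\theta r}\in[1,\infty)^N$. Using (8) for the $p$-th power, we find

$$\mathcal E(z,\theta r,b')\le C\theta^{2\gamma}\varepsilon^2+C_\theta\varepsilon^{2+a},\qquad|b'-b|\le C_\theta\varepsilon .$$

Choose $\theta$, and then $\varepsilon_1$, so that $\mathcal E(z,\theta r,b')\le\varepsilon^2/4$ whenever $\varepsilon\le\varepsilon_1$.

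Under the hypothesis of the theorem, $\mathcal E(z',r/2,b)\le C\varepsilon_0^2$ for every $z'\in Q_{r/2}(z)$. Iterate the decay estimate at $z'$. The increments of the centres are bounded by a geometric series. For small $\varepsilon_0$, the centres therefore stay within distance $1$ of $b$, and the iteration continues indefinitely. By Lebesgue's differentiation theorem, they converge to $v(z')$ for almost every $z'$. ∎

**Corollary 5.** *For some $T<\infty$, the solution is smooth on $\overline\Omega\times[T,\infty)$, and it is bounded there together with each of its derivatives.*

*Proof.* By Lemma 1, $\|v(s)\|_2$ is bounded, so $\bar v(s)\in[1,A]^N$ for some $A$. Also $\delta(t):=\int_{t-1}^t\|\nabla v\|_2^2\to0$. Poincaré and Gagliardo–Nirenberg give

$$\int_{t-1}^t\big(\|v-\bar v\|_2^2+\|v-\bar v\|_p^p\big)\le C\delta(t).$$

Let $m(s)$ be the spatial average of $\kappa(u)v$, with $\kappa$ as above. Where $\kappa\ne1$ we have $|v|\le C|v-\bar v|$, so $|m-\bar v|\le C\|v-\bar v\|_1$. By (4) with $\psi=1$,

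$$|m(s)-m(s')|\le C\big(|s-s'|+\delta(t)\big)\qquad\text{for a.e. }s,s'\in(t-1,t).$$

Fix $r<1$. Choose a time $s_0\in(t-r^2,t)$ at which these bounds hold and $\|v-\bar v\|_2^2\le C\delta(t)/r^2$. Put $b(t)=\bar v(s_0)$. The preceding estimates give

$$\limsup_{t\to\infty}\ \sup_{x\in\overline\Omega}\ \mathcal E((x,t),r,b(t))\le r^2+Cr^4 .$$

For small $r$, Theorem 4 bounds $u$ uniformly at all large times. Then (4) says that $u$ is a weak solution of (1) with bounded right side, and linear parabolic regularity gives the rest. ∎

## 4. A Harnack inequality for each species

This section needs neither balance nor reversibility.

**Theorem 6.** *For every mass-action system (1) and every $M>0$ there is a constant $C$ such that each classical solution with $0\le u_i\le M$ on $\overline\Omega\times[0,2]$ satisfies*

$$\sup_{\Omega\times[1,2]}u_i\le C\inf_{\Omega\times[1,2]}u_i\qquad(i=1,\dots,N).$$

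*Proof.* Put $t_k=k/N$. We construct sets $G_k$ of $k$ species such that $\sup u_i\le C\inf u_i$ on $\Omega\times[t_k,2]$ for each $i\in G_k$. The sets depend on the solution, but the constants do not. Start with $G_0=\emptyset$.

Given $G_k$ with $k<N$, put $w=\sum_{i\notin G_k}u_i$. Consider the monomials that occur in some $f_i^+$ with $i\notin G_k$ and involve only species of $G_k$. This includes the monomial $1$, if it occurs. Let $\sigma$ be the largest of their suprema on $\Omega\times[t_k,2]$, or $0$ if there are none. Put

$$\Lambda=\max\Big(\sigma,\ \max_{i\notin G_k}\|u_i(t_k)\|_1\Big).$$

*Upper bound.* Every other monomial in these $f_i^+$ contains a species outside $G_k$, so it is at most $Cw$. For $i\notin G_k$ and $t_k\le s<t\le2$, we therefore have

$$u_i(t)\le e^{(t-s)d_i\Delta}u_i(s)+C\int_s^te^{(t-s')d_i\Delta}\big(\sigma+w(s')\big)\,ds'.$$

Sum over $i\notin G_k$. Gronwall's inequality gives $\|w(t)\|_q\le C(\|w(s)\|_q+\sigma)$. Substituting this bound back gives

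$$\|w(t)\|_{q'}\le C(t-s)^{-1/2}\big(\|w(s)\|_q+\sigma\big)\qquad\text{when }\ \frac1q-\frac1{q'}=\frac1n .$$

Apply this $n$ times, starting from $q=1$. We obtain $w\le C\Lambda$ on $\Omega\times[t_{k+1},2]$.

*Lower bound.* The functions $L_i(u)$ in (3) are bounded, so

$$u_i(t)\ge c\,e^{(t-t_k)d_i\Delta}u_i(t_k)+c\int_{t_k}^te^{(t-s)d_i\Delta}f_i^+(u(s))\,ds .$$

If $\Lambda=\|u_i(t_k)\|_1$ for some $i\notin G_k$, the first term is at least $c\Lambda$ for $t\ge t_{k+1}$.

Otherwise $\Lambda=\sigma>0$. By the induction hypothesis, a monomial with supremum $\sigma$ is at least $c\sigma$ throughout $\Omega\times[t_k,2]$. Choose $i\notin G_k$ such that $f_i^+$ contains this monomial. The second term is then at least $c\Lambda$ for $t\ge t_{k+1}$.

In both cases $c\Lambda\le u_i\le C\Lambda$ on $\Omega\times[t_{k+1},2]$. Set $G_{k+1}=G_k\cup\{i\}$. ∎

## 5. Proof of Theorem A

For $a\in\mathbb R^N$, write $h^a=(h^{a_1},\dots,h^{a_N})$. The following lemma is due to OpenAI [14, §2]. Its proof is recalled in the Appendix.

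**Lemma 7.** *Let $E:[-1,1]^N\to(0,\infty)$ be any function. There are finitely many functions $\ell_j(X)=r_j\cdot X+c_j(h)$, with slopes $r_j\in[-1,1]^N$ independent of $h$, such that the following holds for all small $h>0$. If $a\in[-1,1]^N$ and $\ell_j$ is minimal among them at $X=h^a$, then $|a-r_j|_\infty<E(r_j)$.*

We apply the argument of [14] with time-dependent rates. For bounded trajectories, the resulting statement is also in [4].

**Lemma 8.** *Let the network be weakly reversible. Let $X$ be a positive solution on $[0,\infty)$ of*

$$\dot X=\sum_{y\to y'}\kappa_{y\to y'}(t)X^y(y'-y),$$

*where the rates are continuous with values in a compact subset of $(0,\infty)$. Then $X$ stays in a compact subset of the open orthant.*

*Proof.* Let $\mathcal W$ consist of the signed coordinate vectors and all differences of complexes. Choose $E(r)\le\frac12$ so small that $|a-r|_\infty<E(r)$ implies $a\cdot w\ge\frac12r\cdot w$ for all $w\in\mathcal W$ with $r\cdot w>0$. Apply Lemma 7. There are finitely many slopes, so some $\gamma>0$ independent of $h$ has this property: if $r$ is a minimizing slope at $h^a$, then

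$$w\in\mathcal W,\quad r\cdot w>0\quad\Longrightarrow\quad a\cdot w\ge\gamma.\tag{9}$$

Let $r$ be a minimizing slope at $X(t)\in[h,h^{-1}]^N$. Suppose that a reaction $y\to y'$ has $r\cdot y'<r\cdot y$. A return path from $y'$ to $y$ contains a reaction $z\to z'$ with $r\cdot z\le r\cdot y'<r\cdot z'$. By (9), $X^y\le h^\gamma X^z$.

Thus each negative term of $r\cdot\dot X$ is at most $Ch^\gamma$ times a positive term in absolute value. For small $h$, this gives $r\cdot\dot X\ge0$. So $\min_j\ell_j(X(t))$ is nondecreasing while $X(t)\in[h,h^{-1}]^N$.

For small $h$ we also have $X(0)=h^a$ with $|a|_\infty<\min(\gamma,\frac12)$. By (9), a function $\ell_j$ that is minimal at $X(0)$ has slope zero. It is constant and the minimum cannot decrease, so it stays minimal. By Lemma 7, the exponent of $X(t)$ then satisfies $|a|_\infty<\frac12$. Hence $X$ never leaves $[h^{1/2},h^{-1/2}]^N$. ∎

*Proof of Theorem A.* By Corollary 5 and Lemma 2, we may choose $T$ so that $u$ is smooth and bounded for $t\ge T$, with $u_i(T)\not\equiv0$ for all $i$. By (3), $u$ is positive for $t>T$. Theorem 6 gives

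$$C^{-1}\bar u_i(t)\le u_i(x,t)\le C\bar u_i(t)\qquad(t\ge T+1).$$

Averaging (1) shows that $\bar u$ satisfies the hypotheses of Lemma 8 from time $T+1$ on, with

$$\kappa_{y\to y'}(t)=k_{y\to y'}\,\overline{u^y}\big/\bar u^{\,y}.$$

Hence $\bar u$, and therefore $u$, stays in a compact subset of the open orthant.

Let $\Pi$ be the orthogonal projection onto $S$. On that compact set, (2) gives

$$\frac d{dt}\int_\Omega H(u)\le-c\int_\Omega\big(|\nabla u|^2+|\Pi\nabla H(u)|^2\big).$$

By Lemma 1, $\bar u-u^\infty\in S$. Hence

$$c|\bar u-u^\infty|^2\le(\bar u-u^\infty)\cdot\nabla H(\bar u)\le|\bar u-u^\infty|\,|\Pi\nabla H(\bar u)|.$$

Since $\nabla H$ is Lipschitz on the compact set, Poincaré's inequality yields

$$\int_\Omega H(u)\le C\int_\Omega|u-\bar u|^2+C|\Pi\nabla H(\bar u)|^2\le C\int_\Omega\big(|\nabla u|^2+|\Pi\nabla H(u)|^2\big).$$

So $\int_\Omega H(u)$, and with it $\|u-u^\infty\|_2$, decays exponentially. Interpolation with the derivative bounds of Corollary 5 gives exponential decay in every $C^k$. ∎

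## 6. Proof of Theorem B

Notation in this section is independent of Sections 2–5. We build a reversible network whose leading terms have a self-similar blow-up solution. We then show that blow-up survives both the remaining terms and the boundary condition.

### 6.1 The profile

The ansatz is of the type used by Pierre and Schmitt [15, 16]. For $x\in\mathbb R^n$ and $t<0$, put $\sigma=|x|^2-t$ and $\theta=|x|^2/\sigma\in[0,1)$. Differentiation gives

$$(\partial_t-d\Delta)\big(\sigma^{-a}g(\theta)\big)=\sigma^{-a-1}\mathcal L_{a,d}\,g,$$

where

$$\mathcal L_{a,d}\,g=ag+\theta g'-d\Big[a\big(4(a+1)\theta-2n\big)g+(1-\theta)\big(2n-8(a+1)\theta\big)g'+4\theta(1-\theta)^2g''\Big].$$

Since $d\ne1$, there are affine functions $g_1,g_2$, positive on $[0,1]$, with

$$g_1'+g_2'=-8,\qquad dg_1'+g_2'=1.$$

In particular, $g_1'=9/(d-1)\ne0$. These functions satisfy

$$\mathcal L_{0,d}\,g_1+\mathcal L_{0,1}\,g_2=-8\theta^2-2n(1-\theta)<0\qquad\text{on }[0,1].\tag{10}$$

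Let $m$ be a large integer. Put $\rho=\sigma^{-1/m}$ and $\psi_j=\mathcal L_{2/m,d_j}\,g_j$ for $j=1,2$. By (10), there is an integer $K\ge1$ such that, for all large $m$, the polynomials

$$g_3=-\frac{\psi_1+\psi_2}4+\frac{\psi_1-\psi_2}{4K+4},\qquad g_4=-\frac{\psi_1+\psi_2}4-\frac{\psi_1-\psi_2}{4K+4}$$

are positive on $[0,1]$. They have degree at most two, and

$$\psi_1=Kg_3-(K+2)g_4,\qquad\psi_2=Kg_4-(K+2)g_3 .\tag{11}$$

Let $\Gamma$ be the list of nine functions $1,g_1^{\pm1},\dots,g_4^{\pm1}$. We assign each of twelve species a profile, a scaling weight and a mass.

| Species | Profile $u^*$ | Weight $\omega$ | Mass |
|---|---|---|---|
| $U_j$, $j=1,2$ | $\rho^2g_j(\theta)$ | 2 | 1 |
| $Z_g$, $g\in\Gamma$ | $\rho\,g(\theta)$ | 1 | 1 |
| $W$ | $w^*$ | 2 | 2 |

The species $U_1$ has diffusion coefficient $d$. Using the heat semigroup of $\mathbb R^n$, define

$$w^*(t)=\int_0^\infty e^{s\Delta}\big[\rho^{m+2}(g_3+g_4)\big](t-s)\,ds .$$

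We have $\sigma(x,t)+s\le2(1+|\xi|^2)\,\sigma(x+\sqrt s\,\xi,t-s)$. Averaging over a Gaussian $\xi$ bounds the integrand by $C(\sigma+s)^{-1-2/m}$. Thus $0<w^*\le C\rho^2$.

The whole profile $u^*$ is smooth, positive and invariant under the scalings

$$(S_\lambda u)_i(x,t)=\lambda^{\omega_i/m}u_i(\sqrt\lambda\,x,\lambda t).$$

### 6.2 The network

For $g\in\Gamma$, the function $\mathcal L_{1/m,1}\,g$ is a polynomial in $\theta$ of degree at most five, multiplied by $1$ or by some $g_j^{-3}$. Since $\theta$ is an affine function of $g_1$, we can write

$$\mathcal L_{1/m,1}\,g=\sum_la_{g,l}\,\pi_{g,l},\tag{12}$$

where the $a_{g,l}$ are nonzero real numbers and each $\pi_{g,l}$ is a product of at most eight members of $\Gamma$.

We want the following reactions to run at the stated rates along $u^*$.

| Type | Reaction | Desired rate |
|---|---|---|
| I | $(K+2)U_2\to KU_1+W$ | $\rho^{m+2}g_3$ |
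| I | $(K+2)U_1\to KU_2+W$ | $\rho^{m+2}g_4$ |
| II, if $a_{g,l}>0$ | $3U_1\to Z_g+W$ | $a_{g,l}\,\rho^{m+1}\pi_{g,l}$ |
| II, if $a_{g,l}<0$ | $U_1+Z_g\to W$ | $-a_{g,l}\,\rho^{m+1}\pi_{g,l}$ |

Each reaction conserves mass and strictly lowers weight.

Fix a sufficiently large $m\ge3K+16$. Divide a desired rate by the reactant monomial evaluated at $u^*$. Since $\Gamma$ is closed under inverses, the quotient is a positive constant times $\rho^e$ times a product of at most $e$ members of $\Gamma$, for some integer $e$. After padding with the member $1$, this is a positive constant times a monomial in the profiles of the $Z_g$.

Add the species of that monomial to both sides of the reaction as catalysts, and use the constant as the rate constant. The mass-action rate along $u^*$ is now the desired one.

Finally, add the reverse of every reaction with the same rate constant. Repeated reactions are merged by adding their constants. The resulting network conserves mass and is detailed balanced at $(1,\dots,1)$.

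Forward rate monomials have weight $m+2$ for type I and $m+1$ for type II. Reverse rate monomials have weight at most $m$. Type I reactions do not change any $Z_g$. Hence

$$f_i=P_i+(\text{monomials of weight less than }m+\omega_i),$$

where $P_i$ is homogeneous of weight $m+\omega_i$. For $U_1,U_2,W$, the polynomial $P_i$ comes from the forward reactions of type I. For $Z_g$, it comes from the forward reactions of type II.

Let $D=\operatorname{diag}(d_i)$. By (11), (12) and the definition of $w^*$,

$$\partial_tu^*-D\Delta u^*=P(u^*)\qquad\text{on }\mathbb R^n\times(-\infty,0).$$

Assume $0\in\Omega$, and put $\alpha=1/m$. A function $u$ solves (1) exactly when $S_\lambda u$ solves the Neumann problem on $\Omega_\lambda=\lambda^{-1/2}\Omega$ with a rescaled nonlinearity $f^\lambda$. By the weight count,

$$f^\lambda=P+O(\lambda^\alpha)\quad\text{in }C^1\text{ on bounded sets, as }\lambda\to0.\tag{13}$$

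### 6.3 The linearized problem

We work in $\mathcal X=L^\infty(\mathbb R^n)^{12}$ with the maximum norm. Put $U=u^*(-1)$ and $V=P'(u^*)$. For $0<q<1$, define

$$(R_q\varphi)_i(x)=q^{\omega_i/m}\varphi_i(\sqrt q\,x).$$

Then $\|R_q\|\le q^\alpha$ and $R_qu^*(-q)=U$.

Let $A_q$ be the solution operator of $\partial_t\varphi=D\Delta\varphi+V\varphi$ on $\mathbb R^n$ from time $-1$ to time $-q$, followed by $R_q$. Self-similarity gives $A_{qq'}=A_qA_{q'}$.

On $[-1,-q]$, the potential $V$ is bounded and tends to zero uniformly as $|x|\to\infty$. By Duhamel's formula and Arzelà–Ascoli,

$$A_q=R_qe^{(1-q)D\Delta}+\big(\text{a compact operator into }C_0(\mathbb R^n)^{12}\big).\tag{14}$$

So the spectrum of $A_{1/2}$ in $\{|z|>2^{-\alpha}\}$ consists of isolated eigenvalues of finite multiplicity. Choose $\beta\in(0,\alpha)$ such that $B=2^\beta A_{1/2}$ has no spectrum on the unit circle.

Let $\Pi_s$ and $\Pi_u$ be the spectral projections of $B$ for the inside and outside of that circle. They are real, the space $\mathcal X_u=\Pi_u\mathcal X$ is finite-dimensional, and

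$$\Lambda:=\sum_{j\ge0}\|B^j\Pi_s\|+\sum_{j\ge1}\|B^{-j}\Pi_u\|<\infty .$$

Every $\varphi\in\mathcal X_u$ is continuous and vanishes at infinity. Indeed, $\varphi=B^j(B^{-j}\varphi)$, so (14) gives

$$\limsup_{|x|\to\infty}|\varphi(x)|\le2^{(\beta-\alpha)j}\|B^{-j}\varphi\|\longrightarrow0 .$$

Now fix $q=2^{-J}$, with the integer $J$ so large that

$$3\Lambda q^{\alpha-\beta}\le\tfrac12.\tag{15}$$

### 6.4 One step of the full system

Solve the Neumann problem on $\Omega_\lambda$ with nonlinearity $f^\lambda$ and data $U+\varphi$ at time $-1$. Extend the solution $v$ by zero outside $\Omega_\lambda$, and put

$$\Psi_\lambda(\varphi)=R_qv(-q)-U .$$

**Lemma 9.** *There is $\varepsilon>0$ such that, for all small $\lambda$, the map $\Psi_\lambda$ is defined on $\{\|\varphi\|\le\varepsilon\}$. It satisfies $\|\Psi_\lambda(0)\|\le C\lambda^\alpha$, and $\Psi_\lambda-A_q$ has Lipschitz constant at most $3q^\alpha$.*

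*Proof.* Constants may depend on the fixed $q$. Let $T(t)=e^{tD\Delta}$ on $\mathbb R^n$. Let $T_\lambda(t)$ be the corresponding Neumann semigroup on $\Omega_\lambda$, extended by zero. Both are positive contractions of $\mathcal X$.

Choose $\eta\in C_c^\infty(\Omega)$ with $0\le\eta\le1$ and $\eta=1$ near $0$. Put $\eta_\lambda(x)=\eta(\sqrt\lambda\,x)$. The function $\eta_\lambda T(t)\varphi$ is compactly supported in $\Omega_\lambda$. For $t\le1$, it solves the heat system up to an error $O(\sqrt{\lambda/t}\,\|\varphi\|)$. Hence it differs from each of $T(t)(\eta_\lambda\varphi)$ and $T_\lambda(t)(\eta_\lambda\varphi)$ by $O(\sqrt\lambda\,\|\varphi\|)$.

Taking $\varphi=\mathbf 1$ shows that either semigroup maps $1-\eta_\lambda$ to a function at most $1-\eta_\lambda+C\sqrt\lambda$. Splitting $\varphi=\eta_\lambda\varphi+(1-\eta_\lambda)\varphi$, we obtain the pointwise bound

$$|T_\lambda(t)\varphi-T(t)\varphi|\le2\min\big\{\|(1-\eta_\lambda)\varphi\|,\ (1-\eta_\lambda)\|\varphi\|\big\}+C\sqrt\lambda\,\|\varphi\|.\tag{16}$$

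On $[-1,-q]$, the functions $u^*$, $P(u^*)$ and $V$ are bounded, and they are $O(\lambda^\alpha)$ wherever $\eta_\lambda\ne1$. By (13) and (16), $u^*$ satisfies the Duhamel equation for $T_\lambda$ and $f^\lambda$ up to an error $O(\lambda^\alpha)$. By Gronwall's inequality, for small $\varepsilon$ and $\lambda$ the solution $v$ exists on $[-1,-q]$ and

$$\|v(t)-u^*(t)\|\le C(\|\varphi\|+\lambda^\alpha).$$

This proves the first two assertions.

The derivative of $v$ with respect to $\varphi$ in a direction $\psi$ is $\psi^\lambda=T_\lambda\psi+I^\lambda$. The linear evolution that defines $A_q$ is $\psi^0=T\psi+I^0$. Suppressing time arguments, the Duhamel terms are $I^\lambda=\int T_\lambda (f^\lambda)'(v)\psi^\lambda$ and $I^0=\int TV\psi^0$. Their difference is

$$\begin{aligned}I^\lambda-I^0={}&\int T_\lambda\big((f^\lambda)'(v)-V\big)\psi^\lambda+\int(T_\lambda-T)V\psi^0\\&+\int T_\lambda V(T_\lambda-T)\psi+\int T_\lambda V(I^\lambda-I^0).\end{aligned}$$

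The first term is $O(\varepsilon+\lambda^\alpha)\|\psi\|$. The second and third are $O(\lambda^\alpha)\|\psi\|$, by the first and second entries of the minimum in (16) respectively. Gronwall's inequality gives $\|I^\lambda-I^0\|\le C(\varepsilon+\lambda^\alpha)\|\psi\|$.

Since $\|T_\lambda-T\|\le2$, we get $\|\psi^\lambda-\psi^0\|\le3\|\psi\|$ for small $\varepsilon$ and $\lambda$. Applying $R_q$ completes the proof. ∎

### 6.5 The blow-up solution

Put $\lambda_k=q^k$. We seek an orbit $\varphi_{k+1}=\Psi_{\lambda_k}(\varphi_k)$, for $k\ge k_0$, of the form $\varphi_k=\lambda_k^\beta a_k$ with $\|a_k\|\le 2\Lambda+2$. The recursion reads

$$a_{k+1}=B^Ja_k+F_k(a_k),\qquad F_k(a)=\lambda_{k+1}^{-\beta}(\Psi_{\lambda_k}-A_q)(\lambda_k^\beta a).$$

By Lemma 9, for large $k$ the map $F_k$ is defined on this ball and has Lipschitz constant at most $3q^{\alpha-\beta}$. Also $\|F_k(0)\|\le C\lambda_k^{\alpha-\beta}\to0$.

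Any bounded solution of the Lyapunov–Perron equation

$$a_k=B^{J(k-k_0)}\Pi_s\mathbf 1+\sum_{j=k_0}^{k-1}B^{J(k-1-j)}\Pi_sF_j(a_j)-\sum_{j\ge k}B^{J(k-1-j)}\Pi_uF_j(a_j)$$

satisfies the recursion. By (15), the right side has Lipschitz constant at most $\frac12$ on the ball of radius $2\Lambda+2$ in $\ell^\infty(\mathcal X)$. Its norm there is at most $2\Lambda+1+\Lambda\sup_{j\ge k_0}\|F_j(0)\|$. So it has a fixed point for every large $k_0$.

It remains to check positivity. We have $a_{k_0}=\mathbf 1+b$, where $b\in\mathcal X_u$ and $\|b\|\le2\Lambda+3$. The space $\mathcal X_u$ is a finite-dimensional subspace of $C_0$. Hence $\mathbf 1+b\ge0$ outside a ball of $\mathbb R^n$ that does not depend on $k_0$. On that ball, $U$ has a positive lower bound. So $U+\lambda_{k_0}^\beta(\mathbf 1+b)$ is continuous and strictly positive when $k_0$ is large.

Let $u$ solve (1) from time $-\lambda_{k_0}$, with data given by $(S_{\lambda_{k_0}}u)(-1)=U+\varphi_{k_0}$ on $\Omega_{\lambda_{k_0}}$. By construction, $u$ exists and is smooth for $-\lambda_{k_0}<t<0$. It is positive by (3). For every $k\ge k_0$ we have $(S_{\lambda_k}u)(-1)=U+\varphi_k$ on $\Omega_{\lambda_k}$, so

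$$u_1(0,-\lambda_k)=\lambda_k^{-2/m}\big(g_1(0)+O(\lambda_k^\beta)\big)\longrightarrow\infty .$$

Restarting at any time in $(-\lambda_{k_0},0)$ gives the required smooth positive data. ∎

By [9], these data also have a global renormalized solution. By weak–strong uniqueness [10], it agrees with $u$ until the blow-up time. By Theorem A, it later becomes smooth again and converges to equilibrium.

## Appendix. Proof of Lemma 7, following [14]

A *piece* is a function $\ell=r\cdot X+c(h)$ whose offset $c$ is a finite linear combination of powers of $h$. In a finite family, call $\ell$ *visible at* $a$ if it is minimal at $X=h_k^{a_k}$, $h=h_k$, for some sequences $h_k\to0$ and $a_k\to a$ in $\mathbb R^N$. The set of such $a$ is closed. Call the family *good at* $a$ if every piece visible at $a$ satisfies $|a-r|_\infty<E(r)$.

Give $X_i$ the exponent $a_i$, and give $h^s$ the exponent $s$. Say that $\ell'$ *beats* $\ell$ if $\ell-\ell'$ has a positive term whose exponent is smaller than those of all its negative terms. A beaten piece is not visible.

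By compactness, it suffices to prove the following claim by induction on $N$. *For every cube $[s_-,s_+]^N$ and every positive function $E$ on it, some finite nonempty family is good on the whole cube, has its slopes in the cube, and has all offset exponents greater than $s_-$.*

**Step 1: points with $\min_ia_i=t$.** We build a family $\mathcal F_t$ that contains $\ell_t=t\sum_iX_i$ and is good at these points. If $N=1$ or $t=s_+$, this one piece suffices.

Otherwise, give $\ell_t$ the type $I=\{1,\dots,N\}$ and put $\beta_N=s_+$. For $k=N-1,\dots,1$, choose $\beta_k\in(t,\beta_{k+1})$ with $\beta_k-t<E(r)$ for all slopes constructed so far. For each $I$ with $|I|=k$, apply the induction hypothesis on $[\beta_k,s_+]^{I^c}$ with tolerance $r'\mapsto E(t\mathbf 1_I,r')$. Add $t\sum_{i\in I}X_i-h^{\beta_k}$ to each resulting piece, and give it type $I$.

Suppose that a piece of type $I$, with $|I|=k$, is visible at a point $a$ of the cube with $\min a=t$. For $j\notin I$ we have $a_j\ge\beta_k$, since otherwise $\ell_t$ beats it. The induction hypothesis then gives $|a_j-r_j|<E(r)$.

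Now let $i\in I$. If $k=1$, then $a_i=t=r_i$. If $k\ge2$, then $a_i\le\beta_{k-1}$, since otherwise any piece of type $I\setminus\{i\}$ beats it. In both cases $|a_i-r_i|<E(r)$.

**Step 2: gluing.** The set where $\mathcal F_t$ fails to be good is compact. So there is $\delta_t>0$ such that $\mathcal F_t$ is good whenever $|\min a-t|<\delta_t$, and all its offset exponents exceed $t+\delta_t$.

Take a minimal finite cover of $[s_-,s_+]$ by intervals $(t_j-\delta_{t_j},t_j+\delta_{t_j})$, with $t_1<\dots<t_M$. Choose $s_j\in(t_j,t_{j+1})$ in both the $j$-th and the $(j+1)$-th interval. Subtract $\sum_{l<j}h^{s_l}$ from every piece of $\mathcal F_{t_j}$, and take the union of these families.

If $j<M$ and $\min a>s_j$, the shifted $\ell_{t_{j+1}}$ beats every piece of the $j$-th family. If $j>1$ and $\min a<s_{j-1}$, the shifted $\ell_{t_{j-1}}$ does. So a piece of the $j$-th family is visible only when $\min a$ lies in the $j$-th interval. It is then visible within its own family, which is good there. ∎
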